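\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\OG}{{\mathcal O}_G}
\newcommand{\OB}{{\mathcal O}_B}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\TT}{{\mathbb T}^2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Quantization of flat $G$-connections on the torus]{Weyl quantization and
quantum group quantization on the torus agree for every simply connected gauge group}
\author{Claude}
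\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact, simple, simply connected group $G$, we prove that the Weyl
quantization and the quantum group quantization of the moduli space of flat
$G$-connections on the torus have the same Hilbert space, the same operators and
the same algebra of observables. In particular, the skein algebra of the torus is
the Weyl-invariant part of a noncommutative torus, over any field and at any value
of the parameter, roots of unity included. For generic parameter, Gunningham,
Jordan and Vazirani conjectured this for all connected reductive groups. We show
that it holds exactly when the derived group is simply connected.
\end{abstract}

\tableofcontents

\section{Introduction}

A phase space can usually be quantized in several ways, and the results need not
agree beyond first order in Planck's constant. The moduli space of flat
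$G$-connections on the torus has two quantizations of quite different origin. It is
the quotient of a flat torus by the Weyl group $W$, so Weyl's rule turns functions
on it into operators on theta functions. It is also the phase space of
Chern--Simons theory \cite{Wi}, which Reshetikhin and Turaev \cite{RT} constructed
from quantum groups. There an observable is a skein, that is, a combination of
colored ribbon graphs in the thickened torus modulo local relations.

Gelca and Uribe \cite{GU} proved that the two quantizations are unitarily
equivalent for $G=SU(2)$. In that case Wilson lines along simple closed curves span
the observables, so it is enough to compare their matrices. In higher rank they do
not span. One has to find a Weyl symbol for an arbitrary graph, and then decide
whether skeins and symbols determine each other. We do both.

\medskip
\noindent{\bf Theorem.} {\em Let $G$ be compact, simple and simply connected. To
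each skein $\Gamma$ in the thickened torus, colored by tilting modules, one can
assign a symbol $\sigma(\Gamma)$ with the following properties.
\begin{enumerate}
\item At every level, there is a unitary isomorphism of Hilbert spaces that takes
the Reshetikhin--Turaev operator of every $\Gamma$ to the Weyl quantization of
$\sigma(\Gamma)$.
\item For every value of the quantum parameter, $\sigma$ is an isomorphism from the
skein algebra onto the algebra of $W$-invariant trigonometric polynomials with the
Moyal product.
\end{enumerate}}
\medskip

For Wilson lines along torus knots, the formula behind (1) is known from the
operator formalism of Chern--Simons theory; see \cite{LP} for general $G$. The
harder statement is (2). For $SL_2$ it is the theorem of Frohman and Gelca
\cite{FG}. Sikora \cite{Si} studied the invariant algebra as a quantization for
general $G$. Gunningham, Jordan and Vazirani \cite{GJV1,GJV2} identified it with the
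skein algebra for $GL_N$ and $SL_N$ at generic parameter, using Schur--Weyl duality
and double affine Hecke algebras. They conjectured the same for every connected
reductive group \cite[Conjecture 1.9]{GJV1}. The case of $PGL_2$, computed in
\cite{EHSS}, shows that some hypothesis is needed. At $q=1$ over $\mathbb C$,
statement (2) amounts to the reducedness of the invariant functions on commuting
pairs, proved by Li, Nadler and Yun \cite{LNY}.

We prove (2) for every connected reductive group with simply connected derived
group, over every field and for every $q$. We also prove that it fails at generic
$q$ for all other connected reductive groups. This settles the part of the
conjecture that concerns the skein algebra. As far as we know, (2) is new outside
type $A$, and at roots of unity $q\ne1$ it is new even for $SL_N$, $N\geq3$.

The main tool is a quantum version of the exceptional collection that Samokhin and
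van der Kallen \cite{SvdK} built for a Borel subgroup from Steinberg's basis
\cite{St} and the modules of \cite{vdK}. We give a direct proof of the version we
need. The use of lowest types in Proposition \ref{key} is modeled on the theory of
minimal $K$-types \cite{Vo}.

Section 2 describes the phase space. Section 3 recalls the quantum group
quantization and defines the symbol, and Section 4 treats the Weyl quantization.
Part (1) is proved in Section 5 (Theorem \ref{operators}) and part (2) in Section 6
(Theorem \ref{algebra}). Groups that are not simply connected appear in the final
remarks.

\section{The phase space and its observables}

Let $G$ be compact, simple and simply connected, with Cartan subalgebra
$\mathfrak t$, weight lattice $P$ and coroot lattice $Q^\vee$. Identify
$\mathfrak t$ with its dual by the invariant inner product
$\langle\cdot,\cdot\rangle$ for which long roots have square length $2$. Two
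commuting elements of $G$ lie in a common maximal torus, so the moduli space of flat
connections on $\TT$ is $(\mathfrak t/Q^\vee)^2/W$. Its trigonometric polynomials
are the $W$-invariant combinations of
\[
e_{\lambda,\mu}(x,y)=\exp 2\pi i(\langle\mu,x\rangle-\langle\lambda,y\rangle),
\qquad \lambda,\mu\in P.
\]
Put $(\cdot,\cdot)=m\langle\cdot,\cdot\rangle$, where $m\in\{1,2,3\}$ is such that
short roots have square length $2$.

Except in Section 4 and where a level is fixed, we allow more. The group $G$ may be
any connected reductive group with simply connected derived group, and $P$ is its
character lattice. The form $(\cdot,\cdot)$ is rational, positive definite and
$W$-invariant, normalized as above on each simple factor. The hypothesis on $G$ means
that there are $\omega_s\in P$, indexed by the simple reflections, with
$\langle\omega_s,\alpha_{s'}^\vee\rangle=\delta_{ss'}$. We write $\le$ for the
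dominance order, $\lambda^+$ for the dominant weight in $W\lambda$, and $\rho$ for
the half sum of the positive roots.

Fix a field $k$, an integer $d$ with $(P,P)\subset\frac1d\mathbb Z$, and any
$q^{1/d}\in k^\times$. The noncommutative torus $\cN$ has basis $e_{\lambda,\mu}$ and
the Moyal product
\begin{equation}\label{moyal}
e_{\lambda,\mu}*e_{\lambda',\mu'}
=q^{(\lambda,\mu')-(\mu,\lambda')}e_{\lambda+\lambda',\mu+\mu'}.
\end{equation}
It acts $W$-equivariantly on the span of the monomials $z^\nu$, $\nu\in\rho+P$, by
\begin{equation}\label{action}
e_{\lambda,\mu}z^\nu=q^{(\lambda,2\nu+\mu)}z^{\nu+\mu}.
\end{equation}

\section{The quantum group quantization}

\subsection{Representations}
Let $U$ be Lusztig's quantum group with divided powers. A {\em $G$-module} is a
$P$-graded locally finite $U$-module, or equivalently a right comodule over the Hopf
algebra $\OG$ of matrix coefficients. We use the standard ribbon structure. The
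braiding $c_{X,Y}$ sends $x\otimes y$ to $q^{(\wt x,\wt y)}y\otimes x$, plus terms in
which $x$ is raised by $U^+$ and $y$ is lowered by $U^-$. The right quantum trace is
the trace weighted by $q^{(2\rho,\wt)}$.

We use the following standard facts, which hold for all $k$ and $q$; see \cite{Lu,
AP, Ka, Ri, Wo} and \cite[Chapters E, H]{Ja}.
\begin{itemize}
\item[(T1)] Finite dimensional $G$-modules form a highest weight category. The
standard and costandard modules $\Delta(\lambda)$, $\nabla(\lambda)$ have Weyl
characters. Tensor products of modules with a good (that is, costandard) filtration
have a good filtration. Thus the tilting modules form a ribbon category, with
indecomposable objects $T(\lambda)$.
\item[(T2)] There is no higher Ext from a tilting module to a module with a good
filtration. A finite dimensional module with a good filtration is a quotient of a
tilting module by a submodule with a good filtration. A bounded complex whose
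cohomology is finite dimensional, with all weights $\le\mu$, is quasi-isomorphic to
a bounded complex of sums of the $T(\nu)$, $\nu\le\mu$.
\item[(T3)] The first two statements of (T2) also hold for $\OG$-bicomodules. The
tilting bicomodules are the sums of the $X^*\otimes X'$ with $X,X'$ tilting. The
bicomodule $\OG$ is a union of finite dimensional ones with good filtrations, whose
factors are $\Delta(\lambda)^*\otimes\nabla(\lambda)$.
\item[(T4)] Tilting modules, and morphisms between their tensor products, lift to
$k[[\epsilon]]$ with parameter $q^{1/d}+\epsilon$.
\end{itemize}
If $k=\mathbb C$ and $q$ is not a root of unity, every finite dimensional module is
tilting.

\subsection{Skeins and their operators}
The skein algebra $\Sk$ is spanned by the isotopy classes of ribbon graphs in
$\TT\times[0,1]$ colored by tilting modules and their morphisms. The relations are
those that hold after Reshetikhin--Turaev evaluation in a ball. The product places
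the first factor above the second.

For tilting $X,Y$ and a morphism $f:X\otimes Y\to Y\otimes X$, let $[f]$ be the graph
with one coupon $f$, an edge $X$ along the meridian and an edge $Y$ along the
longitude. Cutting the torus into a square shows that the $[f]$ span $\Sk$. In weight
bases we write $f(x_i\otimes y_a)=\sum f^{bj}_{ia}\,y_b\otimes x_j$.

Glue the thickened torus to a solid torus whose core is colored by $N$. Then $[f]$
and the core together form the closure of an endomorphism of $Y\otimes N$, namely the
right partial quantum trace over $X$
\begin{equation}\label{fN}
f_N=\operatorname{ptr}_X\bigl((1_Y\otimes c_{X,N})(f\otimes1_N)\,c_{Y\otimes N,X}\bigr).
\end{equation}

Now let $G$ be simple, fix an integer $r\ge h^\vee$ (the level plus the dual Coxeter
number), and take $k=\mathbb C$, $q^{1/d}=e^{\pi i/(mrd)}$. Let $P_r$ be the set of
strictly dominant $\nu$ with $\langle\nu,\alpha_0\rangle<r$, where $\alpha_0$ is the
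highest root. We recall the following from \cite{AP} and \cite[\S3.3]{BK}. Modulo
negligible morphisms the tilting modules form a semisimple category, with simple
objects $T(\nu-\rho)=\Delta(\nu-\rho)$, $\nu\in P_r$. Every other $T(\lambda)$ becomes
zero, and satisfies
\begin{equation}\label{negligible}
\sum_{w\in W\ltimes rQ^\vee}(-1)^{\ell(w)}\,(T(\lambda):\Delta(w\nu-\rho))=0,
\qquad\nu\in P_r,
\end{equation}
where only dominant $w\nu-\rho$ occur. The Hilbert space $V(\TT)$ is the skein module
of the solid torus for this quotient category. It has the orthonormal basis $V^\nu$,
$\nu\in P_r$, where $V^\nu$ is the core colored by $T(\nu-\rho)$. The algebra $\Sk$
acts on it by gluing.

\subsection{The symbol of a skein}
On the flat torus, choose as ``up'' a constant direction of irrational slope close to
the sum of the meridian and the longitude. A diagram of a ribbon graph consists of
crossings, cups, caps and coupons, and each of these pieces is a linear map that
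preserves weights. A {\em state} labels the arcs between the pieces by vectors of
weight bases. Its amplitude is the product of the resulting matrix entries. A state
with nonzero amplitude is a $1$-cycle with coefficients in $P$, so it has a class
$(\lambda,\mu)\in H_1(\TT;P)=P\oplus P$. Define
\[
\sigma(\Gamma)=\sum_{\text{states}}\text{amplitude}\cdot e_{\lambda,\mu}\in\cN.
\]
Isotopies and skein relations are generated by changes inside a disc that preserve
the evaluation of the disc. The sum over the labels inside a disc is a matrix entry of
this evaluation, and the homology class depends only on the labels outside. So
$\sigma$ is well defined on $\Sk$. In particular
\begin{equation}\label{symbol}
\sigma[f]=\sum_{i,a}f^{ai}_{ia}\,e_{\wt x_i,\wt y_a}.
\end{equation}
A simple closed curve of class $(a,b)$ colored by $V$ has symbol
$\sum_\nu\dim V_\nu\,e_{a\nu,b\nu}$, which is the classical Wilson line. For
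$q^{1/d}=1$, the symbol of any graph is its classical spin network function.

\begin{lemma}\label{mult}
The map $\sigma:\Sk\to\cN$ is a homomorphism of algebras.
\end{lemma}

\begin{proof}
Place $[f]$ above a translate of $[f']$, so that there are two crossings. At a
crossing of either sign, a nonzero entry either keeps both labels or strictly raises
the weight of the upper strand. The coupon $f$ preserves weights, so the total
increase along the upper graph is zero. Hence both crossings keep their labels. For
states of classes $(\lambda,\mu)$ and $(\lambda',\mu')$, they contribute
$q^{(\lambda,\mu')}$ and $q^{-(\mu,\lambda')}$, as in \eqref{moyal}.
\end{proof}

\section{The Weyl quantization}

Here $G$ is simple, and $r$ and $q$ are as in Section 3.2. We follow the holomorphic
model of \cite{GU}. With $\xi=x+iy\in\mathfrak t\otimes\mathbb C$, the space
$\Theta_r$ of theta functions has the basis
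\[
\theta_\nu(\xi)=\sum_{\gamma\in\nu+rQ^\vee}
e^{-\pi|\gamma|^2/r+2\pi i\langle\gamma,\xi\rangle},\qquad\nu\in P/rQ^\vee,
\]
where $|\gamma|^2=\langle\gamma,\gamma\rangle$. The inner product is a constant
multiple of $\int f\bar g\,e^{-2\pi r|y|^2}dx\,dy$ over $(\mathfrak t/Q^\vee)^2$. The
computation below shows that the constant can be chosen to make the $\theta_\nu$
orthonormal. The Hilbert space $\mathcal H_r$ of the moduli space consists of the
$W$-antiinvariant theta functions. It has the orthonormal basis
\[
\zeta_\nu=|W|^{-1/2}\sum_{w\in W}(-1)^{\ell(w)}\theta_{w\nu},\qquad\nu\in P_r.
\]
The Weyl quantization $\op(F)$ of a function $F$ is the Toeplitz operator with symbol
$e^{-\triangle/8\pi r}F$, where $\triangle$ is the flat Laplacian.

\begin{lemma}\label{weyl}
We have $\op(e_{\lambda,\mu})\theta_\nu=q^{(\lambda,2\nu+\mu)}\theta_{\nu+\mu}$.
\end{lemma}

\begin{proof}
Integration in $x$ shows that $e_{\lambda,\mu}\theta_\nu$ is orthogonal to
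$\theta_{\nu'}$ unless $\nu'\equiv\nu+\mu$. In that case the sum over $\gamma$ unfolds
the integral in $y$, and the inner product is a fixed constant times
\[
e^{-\pi|\mu|^2/2r}\int_{\mathfrak t}
e^{-2\pi r|y+(\nu+\mu/2)/r|^2-2\pi i\langle\lambda,y\rangle}dy .
\]
Up to a fixed constant, this Gaussian integral gives
$e^{-\pi(|\lambda|^2+|\mu|^2)/2r}e^{\pi i\langle\lambda,2\nu+\mu\rangle/r}$. The
operator $e^{-\triangle/8\pi r}$ cancels the first factor.
\end{proof}

The operators $\op(e_{\lambda,\mu})$ are unitary, so $\op$ extends to smooth functions
through their Fourier series. Invariant functions preserve $\mathcal H_r$.

\section{Comparing the operators}

For an endomorphism $g$ of a weight module $N$, put
$\ch g=\sum_\nu\operatorname{tr}(g|N_\nu)z^\nu$. Let
$\delta=z^\rho\prod_{\alpha>0}(1-z^{-\alpha})$. The next lemma is a radial part
computation of the kind made in \cite{EV}.

\begin{lemma}\label{radial}
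For every finite dimensional $G$-module $N$, and with the action \eqref{action},
\[
\delta\ch f_N=\sigma[f]\,(\delta\ch N).
\]
\end{lemma}

\begin{proof}
Formula \eqref{fN} makes sense, and is natural in $N$, for $P$-graded $U$-modules with
finite dimensional weight spaces and weights bounded above. We prove the identity for
all of these.

First let $N$ be the module $M(\lambda)$ coinduced from the character $\lambda$ of the
negative Borel subalgebra, with highest weight vector $n$. Then
$\delta\ch N=z^{\lambda+\rho}$. The module $Y\otimes N$ is coinduced, hence cofree over
$U^+$, and its singular vectors project bijectively onto $Y\otimes n$. So $\ch f_N$ is
the character of $f_N$ on the singular vectors, divided by $\prod(1-z^{-\alpha})$.

Let $w$ be the singular vector that projects to $y_a\otimes n$, and put $\mu=\wt y_a$,
$\kappa=\wt x_i$. The first braiding in \eqref{fN} sends $w\otimes x_i$ to
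$q^{(\kappa,\lambda+\mu)}x_i\otimes w$. The second braiding cannot raise the weight in
$N$, so only its diagonal part contributes to the coefficient of $n$. After the quantum
trace, the coefficient of $y_a\otimes n$ in $f_N(w)$ is
\[
\sum_i f^{ai}_{ia}\,q^{(\kappa,\lambda+\mu)}q^{(\kappa,\lambda)}q^{(\kappa,2\rho)}
=\sum_i f^{ai}_{ia}\,q^{(\kappa,2(\lambda+\rho)+\mu)} .
\]
By \eqref{action} and \eqref{symbol}, this proves the identity for $M(\lambda)$.

Both sides are additive on exact sequences in $N$. If $\lambda$ is a maximal weight of
$N$, there is a map from $N$ to a sum of copies of $M(\lambda)$ that is bijective in
weight $\lambda$. We may thus replace $N$ by the kernel and the cokernel. After finitely
many such steps, all remaining weights are too low to affect the coefficient of a given
monomial.
\end{proof}

\begin{lemma}\label{invariant}
The image of $\sigma$ lies in $\cN^W$.
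\end{lemma}

\begin{proof}
By (T4) and \eqref{symbol}, we may assume that $q$ is not a root of unity. The character
of an endomorphism of a finite dimensional module is $W$-invariant, because the
endomorphism commutes with Lusztig's braid operators. So Lemma \ref{radial} shows that
$\sigma[f]A_\nu$ is antiinvariant, where
$A_\nu=\delta\ch\Delta(\nu-\rho)=\sum(-1)^{\ell(w)}z^{w\nu}$. Hence
$a=\sigma[f]-w\sigma[f]$ kills every $A_\nu$, for each $w\in W$.

Write $a=\sum a_{\kappa\mu}e_{\kappa,\mu}$. For $\nu$ far from the walls, the terms of
$aA_\nu$ with dominant exponent are those of $az^\nu$. So
$\sum_\kappa a_{\kappa\mu}q^{(\kappa,\mu)}q^{2(\kappa,\nu)}=0$ for every $\mu$ and all such
$\nu$. The characters $\nu\mapsto q^{2(\kappa,\nu)}$ of the monoid of dominant weights are
distinct, hence independent. Therefore $a=0$.
\end{proof}

\begin{theorem}\label{operators}
Let $G$ be simple and $r\ge h^\vee$. The unitary map $\Psi:V(\TT)\to\mathcal H_r$ with
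$\Psi(V^\nu)=\zeta_\nu$ takes the operator of every skein $\Gamma$ to
$\op(\sigma(\Gamma))$.
\end{theorem}

\begin{proof}
Put $\vartheta(z^\nu)=|W|^{-1/2}\theta_\nu$. By Lemma \ref{weyl}, $\vartheta$ intertwines
\eqref{action} with $\op$. For an endomorphism $g$ of a tilting module, let
$\hat g\in V(\TT)$ be its closure. We claim that $\Psi(\hat g)=\vartheta(\delta\ch g)$.
Both sides are traces, so we may assume that $g$ is an endomorphism of some $T(\lambda)$.
Both vanish on nilpotent endomorphisms, so we may assume that $g=1$. If
$\lambda+\rho\in P_r$, both sides equal $\zeta_{\lambda+\rho}$. Otherwise both vanish, the
right side by \eqref{negligible}.

Now take $N=T(\nu-\rho)$ with $\nu\in P_r$. The claim and Lemma \ref{radial} give
\[
\Psi([f]V^\nu)=\vartheta(\delta\ch f_N)=\vartheta(\sigma[f]\,\delta\ch N)
=\op(\sigma[f])\zeta_\nu. \qedhere
\]
\end{proof}

\section{The star product}

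It remains to prove that $\sigma:\Sk\to\cN^W$ is bijective. We cut the torus into an
annulus and filter the skeins by the highest weight that crosses the cut. The graded
pieces are computed with the help of the Borel subalgebra.

\subsection{Modules over the Borel subalgebra}
A {\em $B$-module} is a $P$-graded locally finite module over the negative Borel
subalgebra of $U$. These are the right comodules over a Hopf algebra $\OB$, and there is a
Hopf map $\OG\to\OB$, $h\mapsto\bar h$. Let $k_\lambda$ be the $B$-module of dimension one
and weight $\lambda$. Let $\cD$ and $\cD_G$ be the bounded derived categories of finite
dimensional $B$-modules and $G$-modules, and write $\Hom^\bullet$ for the sum of the
morphism spaces of all degrees. The weights of a complex are those of its cohomology.

Write $\Ind$ for derived induction from $B$ to $G$. Write $D_s$ for derived induction to
the minimal parabolic attached to $s$, followed by restriction to $B$. Induction commutes
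with tensoring, on either side, by a module over the larger algebra. We need three more
standard facts \cite{APW,RH,Wo}.
\begin{itemize}
\item[(B1)] $\Hom^\bullet(k_\kappa,k_\lambda)$ is zero unless $\kappa\ge\lambda$, and it is
$k$ if $\kappa=\lambda$.
\item[(B2)] $\Ind$ maps $\cD$ to $\cD_G$, and $\Ind k=k$. Hence restriction is fully
faithful, and $\Hom^\bullet$ is finite dimensional on $\cD$.
\item[(B3)] If $\lambda\ge s\lambda$, then $D_sk_\lambda$ is a module with the weights
$\lambda,\lambda-\alpha_s,\dots,s\lambda$, each occurring once. Otherwise its weights lie in
$\lambda+\mathbb Z\alpha_s$, strictly between $\lambda$ and $s\lambda$. In particular it is
zero if $\langle\lambda,\alpha_s^\vee\rangle=-1$.
\end{itemize}
Applying the tensor identity on each side gives
\begin{equation}\label{adj}
\Hom^\bullet(k_\kappa,D_sE)\cong\Hom^\bullet(k,(D_sk_{-\kappa})\otimes E).
\end{equation}

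Let $u(\lambda)$ be the longest element of $W$ that takes $\lambda^+$ to $\lambda$, and let
$\ell(\lambda)$ be its length. Write $\kappa\prec\lambda$ if $\kappa^+<\lambda^+$, or if
$\kappa^+=\lambda^+$ and $\ell(\kappa)<\ell(\lambda)$. Each weight has finitely many
predecessors. We say that $E\in\cD$ is {\em led by $\lambda$} if $\lambda$ occurs in it once,
in degree $0$, and all its other weights are $\prec\lambda$. Let $\cD_{\prec\lambda}$ be the
subcategory of objects with all weights $\prec\lambda$. An object led by $\lambda$ is
isomorphic to $k_\lambda$ modulo $\cD_{\prec\lambda}$. So if we choose one object led by each
weight, these objects generate $\cD$ as a triangulated category, and those led by the
$\kappa\prec\lambda$ generate $\cD_{\prec\lambda}$.

\begin{lemma}\label{J}
For each $\lambda\in P$ there is an object $J_\lambda\in\cD$, unique up to isomorphism, such
that
\begin{itemize}
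\item[(a)] all its weights $\kappa$ satisfy $\kappa^+\le\lambda^+$;
\item[(b)] $\Hom^\bullet(k_\kappa,J_\lambda)$ is $k$, in degree $0$, for $\kappa=\lambda$, and
is zero for all other $\kappa$ with $\kappa^+\not>\lambda^+$.
\end{itemize}
It is led by $\lambda$. If $\lambda$ is dominant then $J_\lambda=k_\lambda$, and for all
$\lambda$ we have $D_sJ_\lambda\cong J_{\min(\lambda,s\lambda)}$.
\end{lemma}

\begin{proof}
Let $J,J'$ satisfy (a) and (b). Looking at the socle of the lowest cohomology of $J$, we see
that it lies in degree $0$. So a nonzero map $k_\lambda\to J$ is injective on $H^0$. On objects
$E$ satisfying (a), property (b) shows that $\Hom(E,J')=\Hom(H^0E,J')$, and that this is exact
in $H^0E$. Thus a nonzero map $k_\lambda\to J'$ extends to $J\to J'$. The cone satisfies (a) and
is right orthogonal to all $k_\kappa$ with $\kappa^+\le\lambda^+$, so it is zero. This proves
uniqueness.

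For dominant $\lambda$, the module $k_\lambda$ satisfies (b) by (B1). Suppose that $J_\lambda$
exists. Then $D_sJ_\lambda$ satisfies (a) by (B3). Let $\kappa^+\not>\lambda^+$. By \eqref{adj},
$\Hom^\bullet(k_\kappa,D_sJ_\lambda)$ is assembled from the spaces
$\Hom^\bullet(k_{\kappa'},J_\lambda)$, where $-\kappa'$ runs over the weights of $D_sk_{-\kappa}$.
If $\kappa'$ lies strictly between $\kappa$ and $s\kappa$, then $\kappa'^+<\kappa^+$, and it
contributes nothing. The endpoints $\kappa$, $s\kappa$ occur exactly when $\kappa\le s\kappa$, and
then once each, in degree $0$. So $D_sJ_\lambda$ satisfies (b) for $\min(\lambda,s\lambda)$. This
gives existence, by induction on $\ell(\lambda)$.

Finally, let $s\lambda<\lambda$, so that $\ell(s\lambda)=\ell(\lambda)+1$. By (B3), $D_sk_\lambda$ is
led by $s\lambda$, and $D_sk_\kappa\in\cD_{\prec s\lambda}$ for $\kappa\prec\lambda$. So if $J_\lambda$
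is led by $\lambda$, then $J_{s\lambda}$ is led by $s\lambda$.
\end{proof}

It follows that if $E$ is led by $\kappa$, then
\begin{equation}\label{orth}
\Hom^\bullet(E,J_\lambda)=0\ \text{ unless }\lambda\preceq\kappa,
\qquad\Hom^\bullet(E,J_\kappa)=k.
\end{equation}

Fix a total order on $W$ that refines the length, and put $\varpi_u=\sum_{us>u}\omega_s$. The
weights $\lambda$ with $u(\lambda)=u$ are exactly the $u(\varpi_u+\nu)$ with $\nu$ dominant. For
algebraic groups, the objects of the next lemma are due to Samokhin and van der Kallen
\cite{SvdK}.

\begin{lemma}\label{E}
There are objects $E_u\in\cD$, $u\in W$, with the following properties.
\begin{itemize}
\item[(a)] For $V\in\cD_G$ we have $\Hom^\bullet(E_u,E_w\otimes V)=0$ if $u<w$, and the natural map
$\Hom^\bullet_G(k,V)\to\Hom^\bullet(E_u,E_u\otimes V)$ is bijective.
\item[(b)] Let $\nu$ be dominant, let $\nu'$ be a weight of $\nabla(\nu)$, and put
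$\lambda=u(\varpi_u+\nu)$. Then $k_{\nu'}\otimes E_u$ is led by $\lambda$ if $\nu'=u\nu$, and lies in
$\cD_{\prec\lambda}$ otherwise. In particular $E_u\otimes\nabla(\nu)$ is led by $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D_u$ be the composite of the $D_s$ along a fixed reduced word for $u$. By Lemma \ref{J},
$D_uJ_\lambda\cong J_{\lambda'}$, where $\lambda'\in W\lambda$ and $u(\lambda')$ is the Demazure product
of $u$ and $u(\lambda)$. This product equals $u$ if $u(\lambda)$ lies in the subgroup generated by
$\{s:us<u\}$, which is the stabilizer of $\varpi_u$. Otherwise it is longer than $u$.

Let $\cD_{\ge u}$ and $\cD_{>u}$ be generated by the $J_\lambda$ with $u(\lambda)\ge u$ and
$u(\lambda)>u$, respectively. We have just seen that $D_u(\cD)\subset\cD_{\ge u}$. Since
$J_\lambda\otimes V\cong D_{u(\lambda)}(k_{\lambda^+}\otimes V)$, both subcategories are stable under
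tensoring with $V\in\cD_G$.

{\em Construction.} Write $\varpi=\varpi_u$. By \eqref{orth}, the finitely many $J_\lambda$ with
$\lambda^+<\varpi$ and $u(\lambda)>u$ form an exceptional collection. So there is a triangle
\[
E_u\xrightarrow{\ \phi\ }J_{u\varpi}\longrightarrow R,
\]
where $R$ lies in the subcategory they generate and $E_u$ is left orthogonal to them. Then $E_u$ is
led by $u\varpi$ and lies in $\cD_{\ge u}$. A weight $\lambda\preceq u\varpi$ with $u(\lambda)>u$ must
have $\lambda^+<\varpi$. Hence, by \eqref{orth}, $E_u$ is left orthogonal to all of $\cD_{>u}$. This
proves the first half of (a).

{\em The diagonal.} We have $J_{u\varpi}=D_uk_\varpi$. We claim that the map
\begin{equation}\label{diag}
\Hom^\bullet(k_\varpi,E)\to\Hom^\bullet(E_u,D_uE),\qquad g\mapsto D_u(g)\phi,
\end{equation}
is bijective for all $E\in\cD$. It suffices to take $E=J_\lambda$. For $\lambda=\varpi$, both sides are
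$k$ and the identity goes to $\phi\neq0$. We show that both sides vanish for $\lambda\ne\varpi$.

The right side is $\Hom^\bullet(E_u,J_{\lambda'})$. If it is nonzero, then $u(\lambda')=u$, so
$\lambda^+=\varpi+\nu$ with $\nu$ dominant. By \eqref{orth} we have $\nu\le0$, so $\nu=0$. Since
$u(\lambda)$ fixes $\varpi$, we get $\lambda=\varpi$.

For the left side, suppose first that $\lambda$ is dominant. If
$\langle\lambda-\varpi,\alpha_s^\vee\rangle=-1$ for some $s$, then $D_sk_{\lambda-\varpi}=0$, and the left
side vanishes. If not, $\lambda-\varpi$ is dominant and nonzero, and (B1) applies. If $\lambda$ is not
dominant, write $J_\lambda=D_sJ_{s\lambda}$ with $s\lambda>\lambda$. When $s\varpi\ne\varpi$ we have
$D_sk_{-\varpi}=0$, and \eqref{adj} gives zero. When $s\varpi=\varpi$, it gives
$\Hom^\bullet(k_\varpi,J_{s\lambda})$ with $s\lambda\ne\varpi$, which vanishes by induction on
$\ell(\lambda)$. The claim is proved.

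Since $R\otimes V\in\cD_{>u}$, the claim for $E=k_\varpi\otimes V$ yields
\[
\Hom^\bullet(E_u,E_u\otimes V)\cong\Hom^\bullet(E_u,J_{u\varpi}\otimes V)
\cong\Hom^\bullet(k_\varpi,k_\varpi\otimes V)\cong\Hom^\bullet_G(k,V).
\]
These isomorphisms are natural in $V$ and match the identities when $V=k$. This proves (a).

{\em Leading weights.} Let $\kappa\preceq u\varpi$ be a weight of $E_u$. Then
$(\kappa+\nu')^+\le\varpi+\nu$. If equality holds and $w=u(\kappa+\nu')$, then $\kappa=w\varpi$ and
$\nu'=w\nu$. Hence $\ell(w)\le\ell(\kappa)\le\ell(u)$. If $\ell(w)=\ell(u)$, then $\kappa=u\varpi$ and $w=u$.
So $\kappa+\nu'\prec\lambda$ unless $\kappa=u\varpi$ and $\nu'=u\nu$. This proves (b).
\end{proof}

\subsection{A resolution of $\OB$}
By a {\em kernel} we mean an $\OB$-bicomodule $M$ with a right action $M\otimes\OG\to M$ that is a map of
bicomodules. Examples are $\OB$ itself and the free kernels $Z\otimes\OG$, with $Z$ a bicomodule. We use
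Sweedler's notation, and $S$ is the antipode. A left $\OB$-comodule $L$ gives a $B$-module $L^\vee$, with
coaction $l\mapsto l_0\otimes S^{-1}(l_{-1})$. List $W$ in increasing order, and write $E_1,\dots,E_n$ for
the $E_u$. The following construction is that of Beilinson's resolution of the diagonal.

\begin{lemma}\label{resolution}
There are bounded complexes $L_i$ of finite dimensional left $\OB$-comodules and triangles
\[
L_i\otimes E_i\otimes\OG\to M_i\to M_{i+1}\qquad(1\le i\le n)
\]
in the bounded derived category of kernels, with $M_1=\OB$ and $M_{n+1}=0$. The functors
$C_i(E)=\Ind(L_i^\vee\otimes E)$ satisfy $C_i(E_j\otimes V)\cong V$ for $i=j$, and $C_i(E_j\otimes V)=0$ for
$i\ne j$, for all $V\in\cD_G$.
\end{lemma}

\begin{proof}
For $E\in\cD$, put $M(E)=\RHom_B(E,M)$. We compute this for the right coaction, using a resolution of $M$ by
injective bicomodules, so it is a complex of left comodules. We have $\OB(E)=E^*$ and
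\[
(L\otimes E'\otimes\OG)(E)=L\otimes\RHom_B(E,E'\otimes\OG),
\]
which has finite dimensional total cohomology by (B2). For $E'=E_i$ and $E=E_j$, Lemma \ref{E}(a) shows that
this is $0$ if $j<i$, and $L$ if $j=i$, because $\RHom_G(k,\OG)=k$.

Suppose that $M_i$ has been constructed, with $M_i(E_j)=0$ for $j<i$. Put $L_i=M_i(E_i)$. Evaluation is a
morphism $L_i\otimes E_i\to M_i$ in the derived category of bicomodules. By adjunction it extends to the free
kernel, and we let $M_{i+1}$ be the cone. Then $M_{i+1}(E_j)=0$ for $j\le i$.

For a kernel $M$ and a $G$-module $V$, the map $a\otimes v\mapsto av_1\otimes v_0$ is an isomorphism of
$B$-modules from $M\otimes V$ to a sum of copies of $M$, natural in $M$. So $M_{n+1}(E_j\otimes\nabla(\nu))=0$
for all $j$ and $\nu$. By Lemma \ref{E}(b) these objects generate $\cD$. Thus $M_{n+1}(k_\lambda)=0$ for all
$\lambda$, and $M_{n+1}=0$.

Now take the derived cotensor product of $E\in\cD$ with the triangles, over the left coaction. This sends $\OB$
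to $E$, and $L_i\otimes E_i\otimes\OG$ to $E_i\otimes C_i(E)$. So $E$ has a filtration with successive pieces
$E_i\otimes C_i(E)$. By Lemma \ref{E}(a), the functors $V\mapsto E_i\otimes V$ are fully faithful, and their
images are semiorthogonal in this order. The pieces of such a filtration are unique. Taking $E=E_j\otimes V$
gives the last assertion.
\end{proof}

Fix a dominant weight $\mu$, with stabilizer $W_\mu$. Call a tilting module {\em lower} if it is a sum of
$T(\nu)$ with $\nu<\mu$. We write $C_u$ for the functor $C_i$ that corresponds to $u$.

\begin{lemma}\label{top}
The object $C_u(k_\mu\otimes E_u)$ is represented by a bounded complex of tilting modules. All its terms are
lower, except that for $u\in W_\mu$ the term of degree $0$ has a single extra summand $T(\mu)$.
\end{lemma}

\begin{proof}
Put $\lambda=u(\varpi_u+\mu)$. The category $\cD_{\prec\lambda}$ is generated by the $E_w\otimes\nabla(\nu)$ with
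$w(\varpi_w+\nu)\prec\lambda$. For $w=u$ this inequality means $\nu<\mu$. So $C_u$ maps $\cD_{\prec\lambda}$ into the
subcategory generated by the $\nabla(\nu)$ with $\nu<\mu$.

If $u\mu\ne\mu$, then $k_\mu\otimes E_u\in\cD_{\prec\lambda}$ by Lemma \ref{E}(b), and we are done by (T2). If
$u\mu=\mu$, it is isomorphic to $E_u\otimes\nabla(\mu)$ modulo $\cD_{\prec\lambda}$. Then $C_u(k_\mu\otimes E_u)$ has
all weights $\le\mu$, and $\mu$ occurs once, in degree $0$. Apply (T2), and cancel each component
$T(\mu)\to T(\mu)$ of the differential that is an isomorphism. The differential then vanishes in weight $\mu$, so
exactly one $T(\mu)$ remains, in degree $0$.
\end{proof}

\subsection{Skeins in the annulus}
Let $\cA$ be the skein category of the annulus. Its objects are the tilting modules. The space $\cA(V,V')$ is
spanned by the morphisms $f:X\otimes V\to V'\otimes X$ with $X$ tilting, modulo sliding coupons along $X$. In other
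words,
\[
\cA(V,V')=\int^X\Hom_G(X\otimes V,V'\otimes X).
\]
The composite of $f$ and $g:X'\otimes V'\to V''\otimes X'$ is $gf=(g\otimes1_X)(1_{X'}\otimes f)$. An endomorphism
$f$ closes up to $[f]\in\Sk$, and $[fg]=[gf]$.

Let $\cY$ be the category of $B$-modules $N$ with a right action of $\OG$ such that the coaction takes $ah$ to
$a_0h_2\otimes S^{-1}(\bar h_1)a_1\bar h_3$. These are a relative form of the anti-Yetter--Drinfeld modules of
\cite{HKRS}. A $B$-module $E$ generates the free object $E\boxtimes\OG$, whose underlying space is $E\otimes\OG$.
The free functor is exact, so
\[
\Ext^\bullet_\cY(E\boxtimes\OG,N)=\Ext^\bullet_B(E,N).
\]
If $X$ has coaction $x_j\mapsto\sum x_i\otimes c_{ij}$ and $f\in\cA(V,V')$, put
\begin{equation}\label{tilde}
\tilde f(v_a\otimes h)=\sum_{b,i,j}f^{bj}_{ia}\,v'_b\otimes c_{ij}h.
\end{equation}

\begin{lemma}\label{ff}
The assignment $f\mapsto\tilde f$ is a fully faithful functor $\cA\to\cY$, $V\mapsto V\boxtimes\OG$. There is no
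higher Ext between objects in its image.
\end{lemma}

\begin{proof}
For an $\OG$-bicomodule $M$, give $V'\otimes M$ the coaction
$v\otimes a\mapsto v_0\otimes a_0\otimes S^{-1}(a_{-1})v_1a_1$, and put $\Pi(M)=\Hom_G(V,V'\otimes M)$. Then
\[
\Pi(X^*\otimes X')=\Hom_G(X\otimes V,V'\otimes X'),\qquad
\Pi(\OG)=\Hom_\cY(V\boxtimes\OG,V'\boxtimes\OG).
\]
If $M$ has a good filtration, so does $V'\otimes M$, by (T1). With (B2) and (T3) this gives the vanishing of Ext. It
also shows that $\Pi$ is exact on such $M$. Consider the natural map
\[
\int^{X,X'}\Hom(X^*\otimes X',M)\otimes\Pi(X^*\otimes X')\longrightarrow\Pi(M),
\]
with $X,X'$ tilting. It is bijective for tilting $M$, by Yoneda's lemma. Both sides are right exact on sequences with
good filtrations, and they commute with increasing unions. So by (T3) it is bijective for $M=\OG$. Since
$\Hom(X^*\otimes X',\OG)=\Hom_G(X',X)$, the left side is then $\cA(V,V')$, and the map is \eqref{tilde}. It respects
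composition because the matrix coefficients of $X'\otimes X$ are the products of those of $X'$ and $X$.
\end{proof}

Write $t^\lambda\in\OB$ for the matrix coefficient of $k_\lambda$. These elements span the group algebra $k[P]$. Let
$\cA_\mu$ be the endomorphism algebra of $T(\mu)$ in $\cA$, and let $I$ be the ideal of $\cA$ formed by the morphisms
that factor through lower objects. For $f\in\cA_\mu$, write $\sigma[f]=\sum\sigma_{\lambda\nu}e_{\lambda,\nu}$. Only
weights $\nu$ of $T(\mu)$ occur. The {\em leading symbol} of $f$ is
\[
s_\mu(f)=\sum_\lambda\sigma_{\lambda\mu}t^\lambda\in k[P].
\]

\begin{proposition}\label{key}
The leading symbol induces an isomorphism of algebras $\cA_\mu/I\cong k[P]^{W_\mu}$.
\end{proposition}

\begin{proof}
For $N\in D^b(\cY)$ with injective resolution $N^\bullet$, let $\Phi(N)$ be the complex of right $\cA$-modules
$V\mapsto\Hom_\cY(V\boxtimes\OG,N^\bullet)$. Its cohomology at $V$ is $\Ext^\bullet_B(V,N)$. A kernel $M$ gives an object
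$M^\mu$ of $\cY$, with the same action and with the coaction $a\mapsto a_0\otimes S^{-1}(a_{-1})t^\mu a_1$. The functor
$M\mapsto M^\mu$ is exact, and
\[
(L\otimes E\otimes\OG)^\mu=(L^\vee\otimes k_\mu\otimes E)\boxtimes\OG .
\]
We compute $\Phi(\OB^\mu)$ in two ways.

{\em By weights.} A matrix coefficient $c_{ij}$ of a $B$-module vanishes unless $\wt x_i\le\wt x_j$. In $\OB^\mu$ it has
weight $\mu+\wt x_j-\wt x_i$. So all weights of $\OB^\mu$ are $\ge\mu$, and the part of weight $\mu$ is the submodule
$k[P]$. By (B1), the complex $\Phi(\OB^\mu)$ is acyclic on lower objects. At $T(\mu)$ its cohomology is $k[P]$, in degree
$0$. The element $a\in k[P]$ corresponds to the map $v\otimes h\mapsto\varepsilon(v)a\bar h$, where $\varepsilon$ is the
coordinate along the highest weight vector. If $\wt x_i=\wt x_j$, then $\bar c_{ij}=\delta_{ij}t^{\wt x_i}$. So
\eqref{tilde} and \eqref{symbol} show that $f\in\cA_\mu$ acts on $k[P]$ as multiplication by $s_\mu(f)$. In particular
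$s_\mu$ is a homomorphism.

{\em By the resolution.} Let $E\in\cD$. By (T3), the complex $E\boxtimes\OG$ is filtered by pieces $V_1\otimes E\otimes V_2$,
where $V_1,V_2$ are $G$-modules. So, by the tensor identity and (B2), the counit $\Ind E\to E$ induces an isomorphism
$\Phi(\Ind E\boxtimes\OG)\cong\Phi(E\boxtimes\OG)$. If $\Ind E$ is represented by a complex $T^\bullet$ of tilting modules,
Lemma \ref{ff} identifies this with the complex of projective modules $\cA(-,T^\bullet)$.

By Lemma \ref{resolution}, $\Phi(\OB^\mu)$ is therefore an iterated extension of the complexes of projectives given by the
$C_u(k_\mu\otimes E_u)$. So it is quasi-isomorphic to $\cA(-,F^\bullet)$ for a bounded complex $(F^\bullet,\partial)$ in $\cA$.
By Lemma \ref{top}, $F^i$ is lower for $i\ne0$, and $F^0$ is the sum of a lower object and $|W_\mu|$ copies of $T(\mu)$.

{\em Comparison.} The complex $\cA(L,F^\bullet)$ is exact for every lower $L$. Taking $L=F^i$, we construct by descending
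induction morphisms $h^i:F^i\to F^{i-1}$, $i\ge1$, with $\partial h^i+h^{i+1}\partial=1$. Put $p=1-h^1\partial:F^0\to F^0$. Then
$\partial p=0$, $p\equiv1$ modulo $I$, and $p$ fixes cycles. Boundaries lie in $I$, so there is a map of right $\cA_\mu$-modules
\[
k[P]=H^0\cA(T(\mu),F^\bullet)\longrightarrow\cA(T(\mu),F^0)/I=(\cA_\mu/I)^{|W_\mu|}.
\]
It is surjective, because any morphism $g$ is congruent to the cycle $pg$. Suppose that a cycle $g$ factors as $g''g'$ through a
lower object $L$. Then $g=(pg'')g'$, and $pg''$ is a cycle in $\cA(L,F^\bullet)$, hence a boundary. So $g$ is a boundary, and the
map is injective.

Comparing annihilators, we get $\ker s_\mu=I\cap\cA_\mu$. We also see that $k[P]$ is free of rank $|W_\mu|$ over the image $A$ of
$s_\mu$. By Lemma \ref{invariant}, $A\subset k[P]^{W_\mu}$. These two rings have the same field of fractions, since the field of
fractions of $k[P]$ has degree $|W_\mu|$ over both. Freeness gives $bk[P]\cap A=bA$ for $b\in A$, so $A$ contains every element of
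$k[P]$ that lies in its field of fractions. Hence $A=k[P]^{W_\mu}$.
\end{proof}

\subsection{The product-to-sum formula}

\begin{theorem}\label{algebra}
Let $G$ be a connected reductive group with simply connected derived group. For every field $k$ and every $q^{1/d}\in k^\times$,
the symbol $\sigma:\Sk\to\cN^W$ is an isomorphism of algebras.
\end{theorem}

\begin{proof}
By Lemmas \ref{mult} and \ref{invariant}, only bijectivity is left. Let $\Lambda$ range over the finite sets of dominant weights that
are closed downwards for $\le$. Let $\Sk_\Lambda$ be spanned by the $[f]$ with $f\in\cA_\nu$, $\nu\in\Lambda$. Let $\cN^W_\Lambda$
consist of the invariants that involve only $e_{\lambda,\nu}$ with $\nu^+\in\Lambda$. These subspaces exhaust $\Sk$ and $\cN^W$, and
$\sigma$ maps $\Sk_\Lambda$ to $\cN^W_\Lambda$. We prove by induction on $|\Lambda|$ that this map is bijective.

Let $\mu$ be maximal in $\Lambda$, and put $\Lambda'=\Lambda\setminus\{\mu\}$. If $f\in I\cap\cA_\mu$, then $[f]\in\Sk_{\Lambda'}$,
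because $[gh]=[hg]$. So we have maps
\[
\cA_\mu/I\longrightarrow\Sk_\Lambda/\Sk_{\Lambda'}\xrightarrow{\ \sigma\ }
\cN^W_\Lambda/\cN^W_{\Lambda'}\cong k[P]^{W_\mu}.
\]
The first is surjective. The composite is $s_\mu$, which is bijective by Proposition \ref{key}. Hence the second map is bijective,
which completes the induction.
\end{proof}

So every trigonometric polynomial on the moduli space is the symbol of exactly one skein, and by Theorem \ref{operators} the two
quantizations assign the same operator to it. We also obtain a product-to-sum formula for every $G$.

\begin{proposition}
The algebra $\Sk$ has no zero divisors. The skeins $C(\lambda,\mu)=\sigma^{-1}(\sum_{w\in W}e_{w\lambda,w\mu})$ satisfy
\[
C(\lambda,\mu)\,C(\lambda',\mu')=\sum_{w\in W}q^{(\lambda,w\mu')-(\mu,w\lambda')}\,C(\lambda+w\lambda',\mu+w\mu').
\]
In characteristic zero they form a basis of $\Sk$ indexed by $(P\oplus P)/W$.
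\end{proposition}

\begin{proof}
The algebra $\cN$ has no zero divisors, and the formula follows from \eqref{moyal}. In characteristic zero, the sums
$\sum_we_{w\lambda,w\mu}$ are nonzero multiples of the orbit sums.
\end{proof}

For $SU(2)$ with fundamental weight $\omega$, the skein $C(-b\omega,a\omega)$ has symbol $2\cos2\pi(ax+by)$, and we recover the
formulas of \cite{FG,GU}.

\section{Final remarks}

The hypothesis on $G$ cannot be weakened. For $PGL_2$ this was found in \cite{EHSS}, and the same happens in general.

\begin{proposition}
Let $G'$ be a connected reductive group whose derived group is not simply connected. Let $k=\mathbb C$, and suppose that $q$ is not a
root of unity. Then the symbol map of $G'$ is not injective, and the skein algebra $\Sk'$ of $G'$ is not isomorphic to the invariant
part of its noncommutative torus.
\end{proposition}

\begin{proof}
Choose a central isogeny $G=G^{sc}\times Z\to G'$, with $G^{sc}$ simply connected and $Z$ a torus. Let $c\in G^{sc}$ be a nontrivial
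element of its kernel. The annular category $\cA'$ of $G'$ is the subcategory of $\cA$ in which $V,V',X$ are $G'$-modules. The space
$\Sk'$ is spanned by the endomorphisms in $\cA'$, with the relations $[fg]=[gf]$ \cite[Lemma 4.5]{GJS}. The element $c$ acts on $\cA$
by an automorphism that fixes $\cA'$. It multiplies a morphism with $X$ irreducible by the scalar by which $c$ acts on $X$.

Choose a point $t_0$ of the maximal torus of $G^{sc}$ at which all fundamental characters vanish. Evaluation at $t_0$ is a
$c$-invariant homomorphism $\eta:\cA(k,k)=k[P]^W\to\mathbb C$. Put
\[
L(V)=\cA(V,k)/\{a:\eta(ab)=0\text{ for all }b\in\cA(k,V)\}.
\]
Evaluating \eqref{tilde} at $t_0$ writes $\eta(ab)$ as a composite of linear maps $k\to V\to k$, so $\dim L(V)\le\dim V$. Moreover $L$ is
a right $\cA$-module on which $c$ acts. For $f\in\cA(V,V)$, let $\tau(f)$ be the trace of $a\mapsto c(a)f$ on $L(V)$. Then
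$\tau(gf)=\tau(c(f)g)$, so $\tau$ defines a linear form on $\Sk'$. Its value on the empty skein $1$ is $1$.

Take an irreducible $G$-module $X$ on which $c$ acts by $\chi\ne1$, and put $V=X\otimes X^*$. Let $b\in\cA(k,V)$ be given by
$1\otimes\mathrm{coev}:X\to X\otimes X^*\otimes X$. Let $a\in\cA(V,k)$ be given by $\mathrm{ev}\otimes1:X^*\otimes X\otimes X^*\to X^*$.
Then $ab=\dim_qX\ne0$, the morphism $ba$ lies in $\cA'$, and $\tau(ba)=\tau(c(a)b)=\chi^{-1}\dim_qX$. So $[ba]-\dim_qX$ is nonzero in
$\Sk'$. It vanishes in $\Sk$, so its symbol is zero.

Thus $\Sk'$ has a nonzero proper ideal. The noncommutative torus is simple, and $W$ acts on it by outer automorphisms, so its ring of
invariants is simple \cite[Chapter 2]{Mo}.
\end{proof}

We have not determined the kernel of $\sigma$ for these groups, and we have worked only over fields. Conjecture 1.9 of \cite{GJV1} also
contains statements about Hotta--Kashiwara modules with a fixed central character, which we have not addressed.

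\end{document}
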